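# Testing k-colorability with Θ(log²k / ε) vertices, via bagging

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the number of vertices needed to test $k$-colorability of dense graphs with one-sided error is $\Theta(\log^2k/\varepsilon)$, for all $k\ge2$ and $\varepsilon\le c/k$. The same holds for two-sided error when $\varepsilon\le k^{-C}$. The best previous upper bound was $O(k\log k/\varepsilon)$, and the result answers a problem of Gishboliner and Shapira. The upper bound follows from a multiplicative subsampling theorem for constraint satisfaction problems (CSPs), which also proves a conjecture of Bogdanov and Li. The proof, like Lam and Qian's method, studies a sample optimum through the optima of resampled "bags".

Throughout, $c,C$ denote positive absolute constants that may change from line to line, and logarithms are natural. We write $\mu g=\int g\,d\mu$.

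## 1. Introduction

An $n$-vertex graph is *$\varepsilon$-far* from $k$-colorable if every $k$-coloring has at least $\varepsilon n^2$ monochromatic edges. Such graphs exist only for $\varepsilon<1/(2k)$.

A *tester* with sample size $s$ sees the subgraph induced by $\min(s,n)$ uniformly random vertices. It must accept $k$-colorable graphs and reject $\varepsilon$-far graphs, each with probability at least $2/3$. It is *one-sided* if it always accepts $k$-colorable graphs. Any algorithm that examines at most $s$ vertices can be put in this form by relabeling the vertices at random [GT]. Let $s_1(k,\varepsilon)\ge s_2(k,\varepsilon)$ be the least sample sizes that work for all $n$, for one-sided and general testers respectively.

### Previous results

| Source | Upper bound on $s_1(k,\varepsilon)$ |
|---|---|
| Goldreich, Goldwasser, Ron [GGR] | $\mathrm{poly}(k/\varepsilon)$ |
| Alon, Krivelevich [AK] | $O(k\log k/\varepsilon^2)$ |
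| Sohler [S] | $\tilde O(\mathrm{poly}(k)/\varepsilon)$ |
| Blais, Seth [BS1] | $\tilde O(k/\varepsilon)$ |
| Xu [X], October 2026 | $O(k\log k/\varepsilon)$ |

Alon and Krivelevich proved a lower bound of $\Omega(1/\varepsilon)$, and [X] records $\Omega(\log k/\varepsilon)$ as known. Gishboliner and Shapira [GS, Problem 2.8] asked for the optimal sample complexity, and in particular whether $\mathrm{polylog}(k)\cdot\tilde O(1/\varepsilon)$ suffices.

For CSPs of arity $r$ over an alphabet of size $q$, the best previous bounds are as follows.

- Satisfiability is testable with $\tilde O(qr^3/\varepsilon)$ variables [BS2], or with $\tilde O(r^{12}\log^2q/\varepsilon^7)$ variables [B+].
- The optimum can be estimated to within $\pm\varepsilon$ from $\tilde O(r^{12}\log^2q/\varepsilon^6)$ variables [B+], or from $O_{q,r}(\varepsilon^{-2})$ variables [BW]. For Max-$k$-Cut, $O(\varepsilon^{-2}\log k)$ vertices suffice [BK].

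### New results

**Theorem 1.** Let $k\ge2$.

1. Let $G$ be $\varepsilon$-far from $k$-colorable, and let $C(\log^2k+\log(1/\delta))/\varepsilon\le s\le n$. With probability at least $1-\delta$, a random set of $s$ vertices induces a graph that is $\varepsilon/8$-far from $k$-colorable.
2. $s_1(k,\varepsilon)=\Theta(\log^2k/\varepsilon)$ for all $\varepsilon\le c/k$.
3. $s_2(k,\varepsilon)=\Theta(\log^2k/\varepsilon)$ for all $\varepsilon\le k^{-C}$.

All implied constants are absolute. Bogdanov and Li [BL] conjectured part 1 for $k=2$, allowing polylogarithmic losses. They showed that their conjecture yields an adaptive bipartiteness tester with $O(\varepsilon^{-a})$ queries for some $a<2$.

We now state the general theorem. Let $q,r\ge2$ and let $V$ be a finite set of variables. A *CSP* is a symmetric cost function $W:(V\times[q])^r\to[0,1]$ that vanishes whenever two arguments involve the same variable. For a probability measure $\mu$ on $V$ and an assignment $x\in[q]^V$, let $\mu^x$ be the law of $(v,x_v)$ for $v\sim\mu$. Put
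$$D(\mu)=\min_{x\in[q]^V}\,(\mu^x)^{\otimes r}\,W .$$
For a list $X$ of variables, $D(X)$ denotes $D$ of its empirical measure. For coloring, take $W((u,a),(v,b))=\mathbf 1[uv\in E,\ a=b]$. Then $\varepsilon$-far means $D(\text{uniform})\ge2\varepsilon$.

**Theorem 2.** Let $X$ consist of $s$ independent draws from $\mu$, and let $\gamma,\delta\in(0,1/2]$. With probability at least $1-\delta$,
$$|D(X)-D(\mu)|\le\gamma D(\mu)+C\,\frac{r^2\log(r/\gamma)}{\gamma s}\Big(r\log^2q+\log\frac1\delta\Big).$$

The next theorem shows that, for $r=2$ and constant $\delta$, this is optimal up to the factor $\log(1/\gamma)$.

**Theorem 3.** Let $r=2$, $q\ge C$, $\varepsilon\le1/8$ and $\gamma\in(0,1]$. Distinguishing $D(\mu)\ge\varepsilon$ from $D(\mu)\le(1-\gamma)\varepsilon$ with probability $2/3$ requires $c\log^2q/(\gamma^2\varepsilon)$ samples from $\mu$.

**Corollary 4.** Satisfiability ($D=0$ versus $D\ge\varepsilon$) is testable with one-sided error from $O(r^3\log r\cdot\log^2q/\varepsilon)$ variables. This is optimal for fixed $r$ and $\varepsilon\le c$. The optimum can be estimated to within $\pm\varepsilon$ from $O(r^3\log(r/\varepsilon)\log^2q/\varepsilon^2)$ variables.

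### The method

Lam and Qian [LQ] treat the optimal value of a sampled optimization problem as a function of the empirical distribution. Its first-order term is the cost of one data point at the optimizer. They analyze it through optimal values of random bags drawn from the data.

Our proof parallels both ideas, and we borrow the language of bagging. Differentiating $D$ reduces the problem to the best-response cost $\psi(u)$ of a single variable $u$. We approximate $\psi$ by optima over bags of sizes $\ell,2\ell,4\ell,\dots$, where $\ell\asymp\log q$.

The additional step is to *resample each bag from its conditional law given an independent bag*. This loses only a factor 3 in accuracy. It makes the information that the bags reveal about the sample telescope across scales, so no factor $\log(1/\varepsilon)$ appears.

Several other ingredients have precedents. Small seed samples go back to [GGR]. Bounding selection bias by mutual information is due to Russo and Zou [RZ], and it was combined with chaining in [AAV]. Telescoping entropies appear in correlation rounding [RT] and priority encoding [A+]. Reductions to a best-response problem appear in [BK, BW], and [BW] also uses repeated halving.

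## 2. A bagging inequality

Fix points $u_i^+,u_i^-\in V$ for $1\le i\le m$, with repetitions allowed. For $\sigma\in\{+,-\}^m$ put
$$\bar\mu=\frac1{2m}\sum_i(\delta_{u_i^+}+\delta_{u_i^-}),\qquad \mu_\sigma=\frac1m\sum_i\delta_{u_i^{\sigma_i}},\qquad \Delta=\bar\mu-\mu_\sigma .$$
Thus $\Delta g=\frac1{2m}\sum_i\sigma_i\,(g(u_i^-)-g(u_i^+))$, and $|\Delta g|\le\bar\mu|g|$.

Let $\pi$ be a probability measure on a finite set $\mathcal Y$. Fix functions $w_{u,a}:\mathcal Y\to[0,1]$ for $u\in V$ and $a\in[q]$.

**Proposition 5.** Let $\sigma$ be random, with $\mathrm{KL}(\mathrm{law}(\sigma)\,\|\,\mathrm{uniform})\le K$. For each $\sigma$, let $\rho=\rho_\sigma$ be a probability measure on $\mathcal Y$ with $\rho\le e^b\pi$. Put $\psi(u)=\min_a\rho\,w_{u,a}$ and $\Psi=\mathbb E\,\bar\mu\psi$. Then, for $\gamma\in(0,1/2]$,
$$\mathbb E\,\Delta\psi\le\gamma\Psi+C\,\frac{\log(1/\gamma)}{\gamma m}\,(b\log q+K).$$

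By rescaling $\gamma$, it suffices to prove this for $\gamma=2^{-h}$, where $h\ge1$ is an integer, and with $C\gamma\Psi$ as the first term.

Let $\ell=\lceil4+2\log q\rceil$. A *bag of level $j\ge0$* is a list $Y$ of $T_j=\ell2^j$ independent draws from $\rho$. Its optimal value at $u$ is
$$H_Y(u)=\min_a\frac1{|Y|}\sum_{y\in Y}w_{u,a}(y).$$
For $0\le\alpha\le\beta$, define the *clip* $[z]_\alpha^\beta=\min(z,\beta)-\min(z,\alpha)$.

### Step 1: accuracy of one bag

**Lemma 6.** Fix $\rho$ and $u$. Write $\psi=\psi(u)$, $\eta=2^{-j}$, and $H=H_Y(u)$ for a bag $Y$ of level $j$. If $\psi=0$, then $H=0$ almost surely. Otherwise:

(a) If $\eta/2\le\alpha\le\beta$, then
$$\mathbb E\big([H]_\alpha^\beta-[\psi]_\alpha^\beta\big)^2\le12\min\{\psi^2,\ \eta\psi,\ \eta\beta^2/\psi\}.$$

(b) If $\beta\ge\max(\eta,4\psi)$, then $[\psi]_{\beta/2}^\beta=0$ and $\mathbb E[H]_{\beta/2}^\beta\le\eta^{1/2}\psi^{3/2}/\beta$.

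*Proof.* Write $T=T_j$. Let $w_1,\dots,w_T$ be the values on the bag of a function $w_{u,a}$ that attains $\psi$, and let $\bar w$ be their mean. Then $0\le H\le\bar w$, which settles the case $\psi=0$. Also $\mathbb E(\bar w-\psi)^2\le\eta\psi$.

Every label has mean at least $\psi$. The Chernoff lower-tail bound and a union bound give, for $z\ge1$,
$$\Pr\big(H\le\psi-\sqrt{z\eta\psi}\big)\le qe^{-\ell z/2}\le e^{-z}.$$
Hence $\mathbb E(\psi-H)_+^2\le2\eta\psi$, and so
$$\mathbb E(H-\psi)^2\le3\eta\psi.\tag{1}$$

Let $S=\sum_iw_i$. If $S\ge1$, then $(S-1)^2\le S^2-S\le\sum_{i\ne i'}w_iw_{i'}$. Taking expectations gives
$$\mathbb E(\bar w-1/T)_+^2\le\psi^2.\tag{2}$$

For (a), the first bound follows from (2), because $0\le[H]_\alpha^\beta\le(\bar w-1/T)_+$ and $0\le[\psi]_\alpha^\beta\le\psi$. The second follows from (1), because clips are 1-Lipschitz. If $\psi\le2\beta$, the third also follows from (1). If $\psi>2\beta$, the two clips differ by at most $\beta$, and only when $H<\psi/2$. By (1), this has probability at most $12\eta/\psi$.

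For (b), we have $[H]_{\beta/2}^\beta\le(\bar w-\beta/2)_+\le(\bar w-\beta/4)_+^2/\beta$. Since $\beta/4\ge\max(\psi,1/T)$, the last numerator has expectation at most $\min(\eta\psi,\psi^2)\le\eta^{1/2}\psi^{3/2}$. ∎

### Step 2: resampled bags

Given $\sigma$, draw two independent bags $Y_j,Y_j'$ of level $j$. Using fresh randomness, draw $Z_j$ from the conditional law of $Y_j'$ given $Y_j$ alone, with $\sigma$ averaged out. Do this independently for all $j$, given $\sigma$.

Then $(Y_j,Z_j)$ has the same law as $(Y_j,Y_j')$, and $\sigma\to Y_j\to Z_j$ is a Markov chain. Write $G_j=H_{Z_j}$. Let $I_j=I(Y_j;Y_j')$ be the mutual information, and set $I_{-1}=0$.

*Accuracy.* For a random function $g$ on $V$, let $\|g\|_p=(\mathbb E\,\bar\mu|g|^p)^{1/p}$. For every function $\phi$ and every $p\ge1$,
$$\|\phi(G_j)-\phi(\psi)\|_p\le3\,\|\phi(H_{Y_j})-\phi(\psi)\|_p.\tag{3}$$
Indeed, $\bar\mu$ is deterministic, so
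$$\|\phi(H_{Z_j})-\phi(H_{Y_j})\|_p=\|\phi(H_{Y_j'})-\phi(H_{Y_j})\|_p\le2\|\phi(H_{Y_j})-\phi(\psi)\|_p .$$
The triangle inequality now gives (3).

*Information.* Data processing gives $I(\sigma;Z_j)\le I(Y_j;Z_j)=I_j$. The $Z_j$ are independent given $\sigma$, so, taking $Z_{-1}$ constant,
$$I(\sigma;Z_{j-1},Z_j)\le I_{j-1}+I_j.\tag{4}$$

Let $\Lambda_j=\mathrm{KL}(\mathrm{law}(Y_j)\,\|\,\pi^{\otimes T_j})$. Since $\rho\le e^b\pi$, we have $0\le\Lambda_j\le bT_j$. The concatenation $(Y_j,Y_j')$ is a bag of level $j+1$, so $I_j=\Lambda_{j+1}-2\Lambda_j$. Therefore
$$\sum_{j\ge0}2^{-j}I_j=2\ell\sum_{j\ge0}\Big(\frac{\Lambda_{j+1}}{T_{j+1}}-\frac{\Lambda_j}{T_j}\Big)\le2\ell b.\tag{5}$$

### Step 3: decoupling

Let $g:V\to\mathbb R$ be determined by a random variable $Z$. For every $\lambda>0$,
$$\mathbb E\,\Delta g\le\frac{I(\sigma;Z)+K}{\lambda m}+\frac\lambda2\|g\|_2^2.\tag{6}$$

To see this, put $F=\lambda m\,\Delta g-\lambda^2m\,\bar\mu g^2/2$. Under the product law $\mathrm{uniform}\otimes\mathrm{law}(Z)$, the inequality $\cosh z\le e^{z^2/2}$ gives $\mathbb Ee^F\le1$. The true law of $(\sigma,Z)$ has divergence at most $I(\sigma;Z)+K$ from this product law. The Donsker–Varadhan inequality $\mathbb E_PF\le\mathrm{KL}(P\|Q)+\log\mathbb E_Qe^F$ then gives (6).

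### Step 4: chaining

Let $\phi_i=[\,\cdot\,]_{2^{-i-1}}^{2^{-i}}$ for $i\ge0$. These layers sum to the identity on $[0,1]$. We follow layer $i$ only through the levels $i,\dots,i+2h$.

Fix $N$. Let $\Phi_j$ be the sum of the $\phi_i$ with $0\le i\le N$ and $j-2h\le i\le j$. Let $\Phi_j'$ be the same sum with the index $i=j$ omitted. Put
$$g_j=\Phi_j(G_j)-\Phi_j'(G_{j-1}),$$
where the second term is zero for $j=0$. Telescoping within each layer gives
$$\psi=\sum_{j=0}^{N+2h}g_j+\sum_{i=0}^N\big(\phi_i(\psi)-\phi_i(G_{i+2h})\big)+\min(\psi,2^{-N-1}).\tag{7}$$

*The first sum.* The functions $\Phi_j$ and $\Phi_j'$ are zero or clips. Their upper endpoints are at most $\gamma^{-2}2^{-j}$. Their lower endpoints are at least $2^{-j-1}$ and $2^{-j}$ respectively. So Lemma 6(a) applies to them at levels $j$ and $j-1$. Also $0\le\Phi_j(\psi)-\Phi_j'(\psi)\le\min(\psi,2^{-j})$.

Write $\xi_j=2^j\psi$. By (3) and Lemma 6(a),
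$$2^j\|g_j\|_2^2\le C\,\mathbb E\,\bar\mu\Big[\psi\min\{\xi_j,1,\gamma^{-4}\xi_j^{-2}\}+\psi\min\{\xi_j,\xi_j^{-1}\}\Big],$$
where points with $\psi=0$ contribute zero. Since $\xi_j$ doubles with $j$, the first minimum sums to $O(h)$ and the second to $O(1)$. Thus
$$\sum_j2^j\|g_j\|_2^2\le Ch\Psi.$$

The function $g_j$ is determined by $(Z_{j-1},Z_j)$. Apply (6) with $\lambda=\gamma2^j/h$, and use (4) and (5):
$$\sum_j\mathbb E\,\Delta g_j\le\frac h{\gamma m}(3\ell b+2K)+C\gamma\Psi.$$

*The second sum.* Fix $\rho$ and $u$ with $\psi(u)>0$, and let $\beta=2^{-i}$. Level $i+2h$ has $\eta=\gamma^2\beta$. Parts (a) and (b) of Lemma 6 give, respectively,
$$\mathbb E\,\big|\phi_i(H_{Y_{i+2h}})-\phi_i(\psi)\big|\le
\begin{cases}C\gamma\,\beta^{3/2}\psi^{-1/2}&\text{if }\beta<4\psi,\\ \gamma\,\psi^{3/2}\beta^{-1/2}&\text{if }\beta\ge4\psi.\end{cases}$$
These bounds sum over $i$ to at most $C\gamma\psi$. By (3) with $p=1$ and the bound $|\Delta g|\le\bar\mu|g|$, the second sum in (7) contributes at most $C\gamma\Psi$ to $\mathbb E\,\Delta\psi$.

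The last term of (7) tends to zero as $N\to\infty$. Since $\ell=O(\log q)$, Proposition 5 follows. ∎

## 3. The upper bounds

Write
$$\mathcal R(\gamma,m,K)=\frac{r^2\log(r/\gamma)}{\gamma m}\,(r\log^2q+K).$$

**Lemma 7 (halving).** Let $\bar\mu$, $\sigma$ and $K$ be as in Proposition 5. For every CSP and every $\gamma\in(0,1/2]$,
$$\mathbb E\,D(\mu_\sigma)\ge(1-\gamma)D(\bar\mu)-C\,\mathcal R(\gamma,m,K).$$

*Proof.* Let $\mu_t=\bar\mu-t\Delta$ for $t\in[0,1]$. Let $x=x(t,\sigma)$ be an optimal assignment for $\mu_t$. Set
$$\mathcal Y=(V\times[q])^{r-1},\qquad w_{u,a}=W((u,a),\cdot),\qquad\rho=(\mu_t^x)^{\otimes(r-1)}.$$
Since $\mu_t\le2\bar\mu$, we have $\rho\le(2q)^{r-1}\pi$, where $\pi=(\bar\mu\otimes\mathrm{uniform}[q])^{\otimes(r-1)}$. Let $\psi_t(u)=\min_a\rho\,w_{u,a}$.

The function $W$ is symmetric and vanishes on repeated variables. So changing $x_u$ to $a$ changes the objective by exactly
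$$r\mu_t(u)\,(\rho\,w_{u,a}-\rho\,w_{u,x_u}).$$
For $t<1$, the measure $\mu_t$ is positive on the support of $\bar\mu$. Optimality therefore gives $\psi_t(u)=\rho\,w_{u,x_u}$ on that support.

The function $t\mapsto D(\mu_t)$ is a minimum of finitely many polynomials. Outside a finite set of $t$, its derivative equals the derivative of a minimizing polynomial. Hence, for all but finitely many $t$,
$$D(\mu_t)=\mu_t\psi_t,\qquad\frac d{dt}D(\mu_t)=-r\,\Delta\psi_t.$$

Let $f(t)=\mathbb E\,D(\mu_t)$ and $d(t)=\mathbb E\,\Delta\psi_t=-f'(t)/r$. Then $\mathbb E\,\bar\mu\psi_t=f+td$. Proposition 5, with parameter $\gamma/(2r)$ and $b=(r-1)\log(2q)$, gives
$$d\le\frac\gamma{2r}(f+td)+\frac Cr\,\mathcal R(\gamma,m,K).$$
Rearranging yields $f'\ge-\gamma f-C\mathcal R(\gamma,m,K)$. Integrating gives $f(1)\ge e^{-\gamma}f(0)-C\mathcal R(\gamma,m,K)$, which proves the lemma. ∎

**Lemma 8.** Let $X$ and $\gamma$ be as in Theorem 2. For every event $\mathcal E$ of probability at least $\delta$, possibly involving additional randomness,
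$$\mathbb E[D(X)\mid\mathcal E]\ge(1-\gamma)D(\mu)-C\,\mathcal R\big(\gamma,s,\log(1/\delta)\big).\tag{8}$$

*Proof.* Generate $X$ as follows. Start with a list $X^N$ of $2^Ns$ independent draws from $\mu$. Obtain $X^i$ from $X^{i+1}$ by keeping one entry of each consecutive pair, chosen by fresh uniform signs $\sigma^i$. Then $X^0$ has the law of $X$, and we take $X=X^0$.

Conditioning on $\mathcal E$ gives a law with divergence at most $\log(1/\delta)$ from the original law. By the chain rule, the new conditional law of $\sigma^i$ given $X^{i+1}$ has *expected* divergence at most $\log(1/\delta)$ from uniform.

Apply Lemma 7 given $X^{i+1}$ and $\mathcal E$, with $\gamma_i=\gamma2^{-i/2}/4$. Since $\mathcal R$ is affine in $K$, averaging gives
$$\mathbb E[D(X^i)\mid\mathcal E]\ge(1-\gamma_i)\,\mathbb E[D(X^{i+1})\mid\mathcal E]-C\,\mathcal R\big(\gamma_i,2^is,\log(1/\delta)\big).$$
We have $\sum_i\gamma_i\le\gamma$. The $i$-th error is at most $C(i+1)2^{-i/2}\mathcal R(\gamma,s,\log(1/\delta))$, so the errors are summable. Finally,
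$$\mathbb E\big[|D(X^N)-D(\mu)|\,\big|\,\mathcal E\big]\le\delta^{-1}\,\mathbb E|D(X^N)-D(\mu)|\to0$$
as $N\to\infty$, by the law of large numbers and the continuity of $D$. ∎

**Proof of Theorem 2.** Let $\mathcal E$ be the event that $D(X)$ is smaller than the right side of (8). If $\Pr(\mathcal E)\ge\delta$, Lemma 8 gives a contradiction. This proves the lower tail.

For the upper tail, assume $s\ge r$, since otherwise $D(X)=0$. Fix an optimal assignment for $\mu$. Let $U$ be its average cost over $r$-tuples of distinct positions of $X$. Then $D(X)\le U$.

As in Hoeffding [H], $U$ is an average over permutations of means of $s'=\lfloor s/r\rfloor$ independent $[0,1]$-valued variables, each with mean $D(\mu)$. By convexity,
$$\mathbb Ee^{\gamma s'U}\le\exp\big((\gamma+\gamma^2)s'D(\mu)\big).$$
So $U\le(1+\gamma)D(\mu)+\log(1/\delta)/(\gamma s')$ with probability at least $1-\delta$. Use $\delta/2$ in each tail. ∎

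The upper bounds in Corollary 4 follow by taking $\gamma=1/2$ and $\gamma=\varepsilon/2$.

**Proof of Theorem 1(1).** Take $\mu$ uniform, so that $D(\mu)\ge2\varepsilon$. Extend the set of entries of $X$ to an $s$-set $S$ by adding random vertices. Then $S$ is uniform.

Let $d(S)$ be the least fraction of pairs of $S$ that are monochromatic edges, over all $k$-colorings. Given $S$, two positions of $X$ with distinct entries form a uniform pair of $S$. Hence $d(S)\ge\mathbb E[D(X)\mid S]$.

Suppose that the event $d(S)<\varepsilon/2$ has probability at least $\delta$. Then (8), with $\gamma=1/2$, gives $\varepsilon/2>\varepsilon-C\mathcal R(1/2,s,\log(1/\delta))$. This is false for the stated $s$. So, with probability at least $1-\delta$, every coloring of $S$ has at least $\frac\varepsilon2\binom s2\ge\varepsilon s^2/8$ monochromatic edges. ∎

The tester that accepts exactly when the sample is $k$-colorable gives the upper bounds in parts 2 and 3.

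## 4. The lower bounds

We use graphs with vertex weights $p_v$ that sum to 1. The *cost* of such a graph is the minimum, over $k$-colorings, of $\sum p_up_v$ over the monochromatic edges $uv$.

Blow up each vertex $v$ to an independent set of about $p_vn$ twins. Some optimal coloring of the blow-up is constant on each such set. So, if the cost exceeds $\varepsilon$, all large blow-ups are $\varepsilon$-far. As $n\to\infty$, sampling vertices becomes independent sampling from the weights. It therefore suffices to prove lower bounds for weighted graphs. The same applies to CSPs.

In Sections 4.2 and 4.3, $k$ is large, and $o(1)$ refers to $k\to\infty$, uniformly in $\varepsilon$.

### 4.1 A planting lemma

Let $Q$ be the uniform measure on a finite set $\mathcal U$. Let $R$ be a random subset of fixed size that contains each point with the same probability $p$. Put
$$J(R,R')=Q(R\cap R')/p^2.$$
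Draw independent copies $R_1,\dots,R_\kappa$ of $R$. Then draw $m$ independent points from the density $f=\frac1{\kappa p}\sum_a\mathbf 1_{R_a}$. Let $P$ be the law of these $m$ points, and put $t=m/\kappa$.

**Lemma 9.** With $R'$ distributed as $R$,
$$\mathrm{KL}(P\,\|\,Q^{\otimes m})\le t^2\max_R\,\mathbb E_{R'}\big[(J-1)^2e^{tJ/\kappa}\big].$$

*Proof.* Let $f'$ be an independent copy of $f$, and let $\tau=t/\kappa$. Jensen's inequality gives
$$\mathrm{KL}=\mathbb E_{f'}\,\mathbb E_{x_i\sim f'}\log\mathbb E_f\prod_if(x_i)\le\mathbb E_{f'}\log\mathbb E_f\langle f,f'\rangle^m.$$
Here $\langle f,f'\rangle=\kappa^{-2}\sum_{a,b}J(R_a,R_b')$. Use $z^m\le e^{m(z-1)}$, independence, and Jensen's inequality again:
$$\mathrm{KL}\le\kappa\,\mathbb E_{f'}\log\mathbb E_R\,e^{\tau\sum_b(J(R,R'_b)-1)}\le\kappa^2\max_R\log\mathbb E_{R'}e^{\tau(J-1)}.$$
The lemma follows from $\mathbb E_{R'}J=1$ and $e^z\le1+z+z^2e^{z_+}$. ∎

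### 4.2 General testers, for $\varepsilon\le k^{-C_0}$

Choose $L$ with $k/8<8^L\le k$. Put $\kappa=8^L/2$, $F=\mathbb F_2^{3L}$ and $\mathcal U=F^3$. Let $R=A^3$, where $A$ is a uniformly random affine subspace of $F$ of codimension $L$. Then $p=8^{-L}$, so $R_1,\dots,R_\kappa$ cover at most half of $\mathcal U$. Let $m=\lfloor\kappa L^2/10\rfloor$.

**The planted sets cannot be detected.** The linear forms that are constant on $A$ form an $L$-dimensional space. Let $j$ be the dimension of its intersection with the corresponding space for $A'$. Then $J=1$ if $j=0$, and $J\le8^j$ always.

A fixed independent $j$-tuple of forms lies in a random $L$-dimensional space with probability at most $2^{-2Lj}$. So dimension $j$ occurs with probability at most $2^{Lj}2^{-2Lj}=2^{-Lj}$. For $1\le j\le L$ we have $tJ/\kappa\le L^28^{j-L}/5\le jL/5$. Lemma 9 gives
$$\mathrm{KL}(P\,\|\,Q^{\otimes m})\le L^4\sum_{j\ge1}\big(64\,e^{L/5}\,2^{-L}\big)^j=o(1).\tag{9}$$

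**Blocking vertices.** Let $B$ consist of $2^L$ copies of each nonconstant affine function $g:F\to\mathbb F_2$. Thus $|B|\le2^{4L+1}$. Join $u=(u_1,u_2,u_3)\in\mathcal U$ to $g\in B$ if $g(u_i)=1$ for some $i$.

A labeling $B\to\{0,1,\dots,\kappa\}$ *blocks* $u$ if $u$ has at least $2^{L-1}$ neighbors with each label $1,\dots,\kappa$. The labeling is *admissible* if it blocks at least half of $\mathcal U$.

*Claim.* With probability $1-o(1)$, there is an admissible labeling in which, for every $a$, no point of $R_a=A_a^3$ has a neighbor labeled $a$.

*Proof.* Exactly $2^L-1$ of the $2^{3L+1}-2$ nonconstant affine functions vanish on $A_a$. So the number of subspaces $A_a$ on which a given $g$ vanishes is binomial, with mean at most $2^{L-2}$. By the Chernoff and union bounds, with probability $1-o(1)$ all these numbers are at most $2^L$.

In that case, for each $a$, give label $a$ to one copy of each nonconstant function that vanishes on $A_a$. Use distinct copies for distinct $a$, and label the remaining copies $0$. No point of $R_a$ has a neighbor labeled $a$.

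If $u\notin R_a$, some $u_i$ lies outside $A_a$. Exactly $2^{L-1}$ of the functions that vanish on $A_a$ equal 1 at $u_i$. So every $u\notin\bigcup_aR_a$ is blocked. ∎

**Enforcing admissibility.** We use coloring gadgets of the kind familiar from NP-completeness proofs. Add a $k$-clique, the *palette*, whose vertices name the colors $0,\dots,k-1$. A vertex can be restricted to a list of colors by joining it to the palette vertices outside that list. Give each vertex of $B$ the list $\{0,\dots,\kappa\}$.

Admissibility is computed from the bits $\mathbf 1[g\text{ has label }a]$ by a circuit of fan-in two and size $k^{O(1)}$. Add a vertex with list $\{0,1\}$ for each input and each gate. The requirement that these vertices describe a correct, accepting computation forbids $k^{O(1)}$ patterns. Each pattern has the form "$v_1,v_2,v_3$ have colors $a_1,a_2,a_3$", with repetitions allowed.

To forbid a pattern, add:

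- for $i=1,2,3$, a vertex $y_i$ adjacent to $v_i$, with list $\{a_i,\kappa+i\}$;
- a vertex adjacent to $y_1,y_2,y_3$, with list $\{\kappa+1,\kappa+2,\kappa+3\}$.

These four vertices can be properly colored exactly when the pattern does not occur.

We obtain a graph $\Gamma\supset B$ on $k^{O(1)}$ vertices. Its proper $k$-colorings restrict on $B$ to exactly the admissible labelings. Now add the vertices of $\mathcal U$, with their edges to $B$ and with lists $\{1,\dots,\kappa\}$.

**Weights.** Let $\theta=64k\varepsilon$. Give $\mathcal U$ total weight $\theta$. Spread weight $1/4$ uniformly on the palette, $1/4$ uniformly on $B$, and $1/2-\theta$ uniformly on the rest of $\Gamma$. For a large enough constant $C_0$, the assumption $\varepsilon\le k^{-C_0}$ implies that $\theta\le1/4$ and that every vertex of $\Gamma$ has weight greater than $\sqrt\varepsilon$.

In the *no instance*, the weight on $\mathcal U$ is uniform. A coloring that is improper on $\Gamma$ costs more than $\varepsilon$. Any other coloring blocks at least half of $\mathcal U$. In every color, a blocked vertex has neighbors of total weight at least
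$$\min\Big\{\frac1{4k},\ \frac{2^{L-1}}{4|B|}\Big\}\ge\frac1{16k}.$$
Such a coloring costs at least $\theta/(32k)=2\varepsilon$. So the no instance has cost greater than $\varepsilon$.

In the random *yes instance*, the weight on $\mathcal U$ is proportional to $f$, and vertices of weight zero are deleted. By the claim, this graph is $k$-colorable with probability $1-o(1)$: give each $u$ a color $a$ with $u\in R_a$.

Suppose that $s\le m/(10\theta)$. By Markov's inequality, more than $m$ samples fall in $\mathcal U$ with probability at most $1/10$. By (9) and Pinsker's inequality, the samples from the two instances are then at total variation distance at most $1/10+o(1)$. A tester needs distance at least $1/3-o(1)$. Hence
$$s_2(k,\varepsilon)\ge\frac m{10\theta}\ge\frac{c\log^2k}\varepsilon .$$

### 4.3 One-sided testers, for $k^{-C_0}\le\varepsilon\le1/(16k)$

A one-sided tester must accept every $k$-colorable sample, because adding isolated vertices extends that sample to a $k$-colorable input. So it suffices to construct a far graph whose samples are usually $k$-colorable.

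Choose $L$ with $4k\le2^L<8k$. Let $\omega$ be a symplectic form on $\mathbb F_2^{2L}$. Let $\mathcal U=\mathbb F_2^{2L}\setminus\{0\}$, with uniform weights, and join $x$ to $y$ when $\omega(x,y)=1$.

**The graph is far.** The matrix $\big((-1)^{\omega(x,y)}\big)$ has operator norm at most $2^L$. So a set $S$ spans at least $(|S|^2-2^L|S|)/4$ edges. Summing over the color classes shows that the cost is at least
$$\frac14\Big(\frac1k-\frac{2^L}{4^L-1}\Big)\ge\frac1{8k}.$$

**Its samples are colorable.** Let $R$ be a uniformly random Lagrangian subspace, that is, an $L$-dimensional subspace on which $\omega$ vanishes, with $0$ removed. It is an independent set, and $p=1/(2^L+1)$. Put $\kappa=\lfloor k/2\rfloor$ and $m=\lfloor\kappa L^2/200\rfloor$.

There are $\prod_{i=1}^L(2^i+1)$ Lagrangians. Of these, $\prod_{i=1}^{L-j}(2^i+1)$ contain a given $j$-dimensional isotropic subspace. A Lagrangian has at most $4\cdot2^{j(L-j)}$ subspaces of dimension $j$. So a random Lagrangian meets a fixed one in dimension $j$ with probability at most $4\cdot2^{-j(j+1)/2}$.

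In that event,
$$J=(2^j-1)\,\frac{2^L+1}{2^L-1}\le2^{j+1}.$$
For $j=0$ we have $J=0$. For $1\le j\le L$ and $L\ge7$, the bound $2^L\le24\kappa$ gives
$$tJ/\kappa\le0.24\,L^22^{j-L}\le0.24\,j^2.$$
Since $0.24<(\log2)/2$, Lemma 9 yields $\mathrm{KL}(P\,\|\,Q^{\otimes m})=O(L^4)$.

Let $\chi$ be the chromatic number of the graph induced by the $m$ points. Under $P$ we always have $\chi\le\kappa$. Hence $Q^{\otimes m}(\chi\le\kappa)\ge e^{-O(L^4)}$.

We boost this probability by concentration, as in Frieze [F]. Changing one point changes $\chi$ by at most 1. So McDiarmid's inequality bounds each tail of $\chi$ at distance $z$ from its mean by $e^{-2z^2/m}$. The lower tail forces
$$\mathbb E\chi\le\kappa+O(\sqrt m\,L^2)\le0.6k.$$
The upper tail then gives $Q^{\otimes m}(\chi>k)\le e^{-k/L^2}$.

**Scaling to $\varepsilon$.** Take $d=\lfloor1/(16k\varepsilon)\rfloor$ disjoint copies of this graph, with uniform weights. The cost is at least $1/(8kd)\ge2\varepsilon$.

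If $s\le dm/2$, a given copy receives more than $m$ samples with probability at most $e^{-m/6}$. So the sample fails to be $k$-colorable with probability at most $d\,(e^{-m/6}+e^{-k/L^2})$. This is $o(1)$, because $d\le k^{C_0}$. Hence $s_1(k,\varepsilon)\ge dm/2\ge c\log^2k/\varepsilon$.

### 4.4 Bounded $k$

Let $\varepsilon\le1/(8k^2)$. Take $K_{k+1}$ with one vertex of weight $\theta=4k\varepsilon$ and the others of equal weight. Its cost is $\theta(1-\theta)/k\ge2\varepsilon$. Samples that miss the light vertex are distributed as samples from $K_k$. So $s_2\ge1/(3\theta)=1/(12k\varepsilon)$.

After adjusting the constants, this covers all $k$ below any fixed threshold. Together with Sections 4.2 and 4.3, it completes the proof of Theorem 1. ∎

### 4.5 Proof of Theorem 3

The construction is modeled on the square-root Merlin–Arthur protocol of Aaronson and Wigderson [AW].

Let $L=\lfloor\log_2q\rfloor$ and use the alphabet $\mathbb F_2^L$. Any surplus symbols duplicate existing ones. There are two kinds of variables:

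- triples $(x,y,z)\in\mathbb F_2^L\times\mathbb F_2^L\times\mathbb F_2$, of total weight $\theta$;
- vectors $v\in\mathbb F_2^L$, with uniform weights totaling $1-\theta$.

Suppose that $(x,y,z)$ has label $a$ and $v$ has label $b$. Their constraint has cost 0 if $a\cdot y=z$ and $a\cdot v=x\cdot b$, and cost 1 otherwise. There are no other constraints.

**Uniform weights on the triples.** Fix $x,y$ and consider the two variables with $z=0$ and $z=1$. Either one of them fails $a\cdot y=z$, or their labels differ. In the first case, at least $1/2$ of their constraints fail, and this case is forced when $y=0$. In the second case, the two values of $a\cdot v$ differ for half of all $v$, so at least $1/4$ of their constraints fail.

For any matrix $M\in\mathbb F_2^{L\times L}$, the following assignment attains these bounds. Give $v$ the label $Mv$. Give $(x,y,z)$ the label $M^{\mathsf T}x$ if $z=x^{\mathsf T}My$. Otherwise give it any label with $a\cdot y=z$, or an arbitrary label if none exists.

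Hence $D=2\theta(1-\theta)\alpha$, where $\alpha=(1+2^{-L})/4$. Choose $\theta\le1/2$ so that $D=\varepsilon$. Then $\theta\le4\varepsilon$.

**Planted weights.** Choose $M$ uniformly, and reweight the triples by the density
$$f_M=1+\gamma(-1)^{z+x^{\mathsf T}My}.$$
The assignment above incurs cost only on triples with $z\ne x^{\mathsf T}My$. So now $D\le(1-\gamma)\varepsilon$.

**Indistinguishability.** We have $\langle f_M,f_{M'}\rangle=1+\gamma^22^{-\operatorname{rank}(M-M')}$. A uniform matrix has rank at most $L/2$ with probability at most $2^{L-L^2/4}$, by a union bound over sets of $\lfloor L/2\rfloor$ spanning columns.

Take $m=\lfloor L^2/(8\gamma^2)\rfloor$ sampled triples. The $\chi^2$-divergence of their planted law from their uniform law satisfies, as $q\to\infty$,
$$1+\chi^2=\mathbb E\langle f_M,f_{M'}\rangle^m\le\exp\big(L^22^{-L/2}/8\big)+e^{L^2/8}\,2^{L-L^2/4}=1+o(1).$$
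As in Section 4.2, at least $m/(10\theta)\ge c\log^2q/(\gamma^2\varepsilon)$ samples are needed. ∎

For the optimality claim in Corollary 4, take $\gamma=1$, use $2\varepsilon$ in place of $\varepsilon$, and blow up. For bounded $q$, use Section 4.4. For $r>2$, place on each $r$-set the conjunction of the constraints on its pairs.

## 5. What remains open

Our lower bound for two-sided colorability testers does not cover $\varepsilon>k^{-C}$. We do not know whether the factor $\log(1/\gamma)$ in Theorem 2 is necessary; for additive estimation over a fixed alphabet, [BW] avoids it. We do not claim that the dependence on $r$ is optimal. Our optimality results concern sampled vertices rather than adaptive edge queries.
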